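\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Non-isotopic Symplectic Surfaces in a $K3$--Surface]
{Homologous Non-isotopic Symplectic Surfaces\\ of Every Positive Genus in a $K3$--Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a very general K\"ahler form on the $K3$--surface, every homology class of positive area and non-negative self-intersection is represented by infinitely many connected symplectic surfaces, no two of which are related by a diffeomorphism. The same holds for the polarization class of every primitively polarized $K3$--surface of degree at least four, such as the hyperplane class of a quartic. In primitive classes the surfaces are topologically isotopic. For tori we treat every K\"ahler form and every class, apart from those in which the relative Seiberg-Witten invariant is forced to be standard.
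\end{abstract}

\maketitle

\section{Introduction}

The smooth curves in a linear system on a complex surface form a connected family, so they are all isotopic. Symplectic surfaces behave differently. Fintushel and Stern \cite{FS3} found infinite families of homologous, non-isotopic symplectic tori in divisible classes (see also \cite{EP1}, \cite{FS4}). Etg\"u and Park \cite{EP2} reached primitive classes in the $K3$--surface $E(2)$. They treated $q[F]+m[R]$, where $F$ is a fiber, $R$ is a rim torus and $(q,m)\neq(1,1)$, using the symplectic form of the elliptic fibration or a small perturbation of it. Fiber classes of other elliptic surfaces were treated in \cite{EP3} and \cite{V}.

Less is known beyond tori. The higher genus families of Smith \cite{Sm} lie in manifolds that are not simply connected, those of Park, Poddar and Vidussi \cite{PPV} lie in specially constructed fiber sums, and both have self-intersection zero. Hayden \cite{Ha} obtained exotic symplectic surfaces of non-zero self-intersection by capping off knotted disks. We know of no earlier infinite family of genus greater than one in $E(2)$, and of none with positive self-intersection in a closed simply connected $4$-manifold.

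Here we fix a K\"ahler form on $E(2)$ in advance. If it is very general, we find infinite families in \emph{every} class that can contain a connected symplectic surface of positive genus. We also treat many special forms, including the Fubini-Study form on a quartic together with the class of a plane section. Some special pairs of a form and a class remain open; they are listed in Remark~\ref{rem:open}.

Our surfaces come from braiding, in the sense of \cite{ADK}, of two symplectic surfaces with orthogonal classes. That even a multiple of the symplectic class can split in this way was observed by Auroux for the $4$-torus \cite[Proposition 9]{Gi}. As in \cite{FS1}, we tell surfaces apart by the Seiberg-Witten invariants of fiber sums. In higher genus we have no Alexander polynomial formula for these invariants. Instead we adapt the skein argument of \cite{FS2} to show that they grow quadratically with the number of twists.

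The main result is stated in Section~\ref{sec:main}. Section~\ref{sec:braid} contains the local constructions, and Sections~\ref{sec:forms} and \ref{sec:pairs} find the pairs of surfaces to be braided. Section~\ref{sec:sw} proves non-isotopy, and the final section applies the argument to $E(n)$.

\section{The $K3$ Lattice and the Main Result}\label{sec:main}

Let $\Lambda=H_2(E(2);\zz)\cong 3U\oplus 2E_8$, where $U$ is the hyperbolic plane and $E_8$ is negative definite. A \emph{hyperbolic pair} is a pair $e,e^*$ with $e^2=(e^*)^2=0$ and $e\cdot e^*=1$. We identify homology with cohomology. A symplectic form on $E(2)$ is \emph{tame} if it tames some integrable complex structure. K\"ahler forms are tame, and tameness is an open condition. By adjunction, a connected symplectic surface in a class $A$ has genus $1+A^2/2$. We use two classification results.

\begin{itemize}
\item[(L)] A primitive embedding of an even lattice of rank less than $k$ into an even unimodular lattice containing $kU$ is unique up to isometry \cite[Theorem I.2.9]{BHPV}.
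\item[(S)] Let $\omega,\omega'$ be tame, and let $\phi$ be an isometry of $\Lambda$ with $\phi[\omega]=[\omega']$. If $\phi$ preserves the orientation of positive $3$-planes, it is induced by a symplectomorphism \cite[Proposition 2.1]{To}.
\end{itemize}

If $\phi$ reverses that orientation, then (S) applies to $-\phi$ and $-\omega'$. In either case some diffeomorphism carries the $\omega$-symplectic surfaces in a class $A$ to the $\omega'$-symplectic surfaces in the class $\phi A$.

\begin{theorem}\label{thm:main}
Let $\omega$ be a tame symplectic form on $E(2)$, and let $A\in\Lambda$ be primitive, with $A^2\geq0$ and $\omega(A)>0$. Put
\[
P=\{\omega(B)\;:\;B\in\Lambda,\ B\cdot A=0\}\subset\rr .
\]
Assume one of the following:
\begin{itemize}
\item[(a)] $P$ is not cyclic;
\item[(b)] $P=0$ and $A^2\geq4$;
\item[(c)] $A^2=0$ and $P\neq\omega(A)\zz$;
\item[(d)] $P=\omega(\Lambda)$ and $P\neq\omega(A)\zz$.
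\end{itemize}
Then for every $d\geq1$ the class $dA$ is represented by infinitely many connected $\omega$-symplectic surfaces, no two of which are related by a diffeomorphism of $E(2)$. For $d=1$ they have simply connected complements and are topologically isotopic.
\end{theorem}

The group $P$ is cyclic exactly when $[\omega]$ lies in a rational $2$-plane containing $A$, and it is zero exactly when $[\omega]\in\rr A$. So (a) and (b) give the following.

\begin{corollary}
{\rm(i)} Let $\omega$ be a K\"ahler form whose class lies in none of the countably many rational $2$-planes of $H^2(E(2);\rr)\cong\rr^{22}$. Then every class $A$ with $A^2\geq0$ and $\omega(A)>0$ contains infinitely many non-isotopic connected symplectic surfaces.

{\rm(ii)} If $[\omega]=H$ is a primitive integral class with $H^2\geq4$, the same holds for every positive multiple of $H$. In particular, a smooth quartic in $\mathbb{CP}^3$ contains infinitely many non-isotopic symplectic surfaces of genus three homologous to a plane section.
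\end{corollary}

\begin{remark}\label{rem:open}
One would like to drop (a)--(d) altogether. We can neither prove nor disprove the resulting statement. For tori, the only case left is that of a primitive class with $P=\omega(A)\zz$, and Proposition~\ref{prop:blind} shows that neither our invariant nor that of \cite{EP2} can settle it. For $A^2>0$, what is left is $P=0$ with $A^2=2$, and the infinite cyclic $P$ not covered by (d). We say nothing about spheres.
\end{remark}

\section{Braiding Along a Circle}\label{sec:braid}

In this section $(X,\omega)$ is any symplectic $4$-manifold.

\begin{definition}
A \emph{hinged pair} is a pair of closed connected symplectic surfaces $\Sigma_1,\Sigma_2\subset X$ whose intersection is a single circle $\gamma$, such that $T\Sigma_1\cap T\Sigma_2=T\gamma$ and $\gamma$ separates neither surface.
\end{definition}

A hinged pair stays hinged when $\omega$ is slightly perturbed. Near $\gamma$ choose coordinates $(x,y,z)\in S^1\times\rr\times\cc$ with
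\[
\omega=dx\wedge dy+\tfrac i2\,dz\wedge d\bar z,\qquad \Sigma_1=\{z=0\},\qquad\gamma=\{y=z=0\}.
\]
Along $\gamma$ the plane $T\Sigma_2$ is symplectic and contains $\partial_x$. Hence $\Sigma_2$ is locally a graph $z=y\,u(x,y)$, oriented by $dx\wedge dy$, with $u\neq0$. In the coordinates $(x,y,z/u)$ we get a neighborhood $S^1\times B$ of $\gamma$, with $B=[-\delta,\delta]\times D^2$, in which $\Sigma_1\cup\Sigma_2$ is $S^1$ times two crossing segments.

Push the segments apart, and regard the result as the trivial two-strand braid. Let $\sigma$ be a half twist, and let $\Sigma(k)$ be the surface obtained by inserting $S^1\times\sigma^{2k+1}$. Write $A_i$ and $g_i$ for the class and genus of $\Sigma_i$. Note that $A_1\cdot A_2=0$.

\begin{lemma}\label{lem:braid}
Each $\Sigma(k)$ can be taken to be a connected symplectic surface of genus $g_1+g_2-1$ in the class $A_1+A_2$.
\end{lemma}

\begin{proof}
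Represent the braid by functions $\beta_1,\beta_2:\rr\to\cc$ with $\{\beta_1(y),\beta_2(y)\}=\{0,y\}$ for $|y|\geq1$, and use the graphs $z=\epsilon\,u(x,y)\beta_j(y/\epsilon)$. Nothing changes where $|y|\geq\epsilon$. Elsewhere $z_x=O(\epsilon)$ and $z_y=O(1)$, so $\omega$ restricts to $(1+O(\epsilon))\,dx\wedge dy$. The surface is connected because $\gamma$ is non-separating. The Euler characteristic is unchanged, and so is the class, since $H_2(S^1\times B)=0$.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let a symplectic surface $C$ meet an oriented symplectic or Lagrangian surface $L$ transversally and positively at a point. The point can be smoothed inside an arbitrarily small ball so that $\omega\geq0$ on the resulting oriented surface, and $\omega>0$ if $L$ is symplectic.
\end{lemma}

\begin{proof}
The symplectic case is standard. Otherwise choose coordinates $q,p\in\cc$ with $\omega=\re(d\bar q\wedge dp)$ and $L=\{p=0\}$. After a $C^1$-small isotopy, $C$ is locally a plane $q=Ep$. A symplectic shear removes the symmetric part of $E$. After rescaling, and conjugating both coordinates if necessary, $C=\{p=iq\}$.

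On an annulus $(q,p)=e^{i\theta}(a(s),ib(s))$ with $a,b$ real, we have $\omega=(ab)'\,d\theta\wedge ds$. Let $(a,b)$ come in along the positive $a$-axis and leave along the diagonal, with $a>0$ and $(ab)'\geq0$. The orientation $d\theta\wedge ds$ induces the symplectic orientation of $C$, and the orientation of $L$ for which the intersection is positive.
\end{proof}

\begin{lemma}\label{lem:mult}
Let $(\Sigma_1,\Sigma_2)$ be hinged, with $A_2^2\geq0$, and let $d\geq1$. Every neighborhood of $\Sigma_2$ contains a surface $\Sigma_2'$ in the class $dA_2$ such that $(\Sigma_1,\Sigma_2')$ is hinged.
\end{lemma}

\begin{proof}
As $\Sigma_2\setminus\gamma$ is connected, $\Sigma_2$ has a normal field $\xi$ that has only positive transverse zeros and is transverse to $T\Sigma_1+T\Sigma_2$ along $\gamma$. For small $\epsilon$, the push-offs along $j\epsilon\xi$ with $0<j<d$ are symplectic and miss $\Sigma_1$. Add them to $\Sigma_2$. If $A_2^2>0$, perturb the sheets near the zeros of $\xi$ and smooth the resulting positive double points. If $A_2^2=0$, connect the sheets by a $C^1$-small cyclic braid over an annulus parallel to $\gamma$ and disjoint from it. In both cases some loop in $\Sigma_2'$ crosses $\gamma$ once.
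\end{proof}

\section{Symplectic Forms on an Elliptic $K3$--Surface}\label{sec:forms}

\subsection{The surface}
Let $Q(x)=x^3-3u^2x+v$ with $u>0$ and $v\in\rr$. Its critical values are $c_\pm=v\pm2u^3$. Inose's equation \cite{In}
\[
y^2=Q(x)+t+t^{-1}
\]
defines an elliptic $K3$--surface $t:X\to\mathbb{CP}^1$ with a section $S$ at infinity. There are fibers of type $II^*$ over $0$ and $\infty$, and the other singular fibers lie where $t+t^{-1}=-c_\pm$. Let $F$ be a regular fiber. We use the same letter for a surface and its class, and put $F^*=S+F$.

Write $t=e^{i\zeta}$. The holomorphic $2$-form is $\Omega=dx\wedge d\zeta/y$. Conjugating $x,y,\zeta$ gives an antiholomorphic involution $\iota$ with $\iota^*\Omega=\bar\Omega$. We use two ranges of parameters:
\[
\text{Type I: }\ c_+=-c_->2,\qquad\qquad\text{Type II: }\ c_+>2,\ \ c_-=0 .
\]

For $-c_+<b<-c_-$, the cubic $Q+b$ has real roots $e_1<e_2<e_3$. On the curve $y^2=Q(x)+b$, let $\alpha$ be the real oval over $[e_1,e_2]$ and $\beta$ the cycle over $[e_2,e_3]$. The periods of $dx/y$ over $\alpha$ and $\beta$ are given by the classical expressions $C\,h(z)$ and $\pm iC\,h(1-z)$. Here $C=2\pi/\sqrt{3u}$, $z=(b+c_+)/(c_+-c_-)$, and
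\[
h(z)={}_2F_1(\tfrac16,\tfrac56;1;z)=\frac1{2\pi}\int_0^1r^{-1/6}(1-r)^{-5/6}(1-zr)^{-1/6}\,dr .
\]
The integral shows that the continuation of $h$ to $\{\im z\leq0,\ z\neq1\}$ satisfies $h\neq0$ and $|\arg h|\leq\pi/6$.

Let $\Gamma$ be the loop $\zeta(s)=s$ in Type I, and $\zeta(s)=s+i\sin s$ in Type II, with $s\in\rr/2\pi\zz$. Along $\Gamma$, the value $b=2\cos\zeta$ stays in the closed lower half plane and avoids $-c_\pm$. So the monodromy is trivial, and the fibers over $\Gamma$ are $\cc/(\zz w_1(s)+\zz w_2(s))$, with origin on $S$ and $w_1=C\,h(z)$. In the fiber coordinate $w$ we have $\Omega=dw\wedge d\zeta$. For a smooth map $\varphi:\Gamma\to\rr/\zz$, define the torus
\[
R_\varphi=\{\,w=r\,w_1(s)+\varphi(s)\,w_2(s)\;:\;r\in\rr/\zz,\ s\in\rr/2\pi\zz\,\}.
\]
On it $\Omega=w_1\zeta'\,dr\wedge ds$. Since $|\arg\zeta'|\leq\pi/4$, the form $\re\Omega$ is positive on $R_\varphi$. Put $R=R_{1/2}$, which misses $S$. The class of $R_\varphi$ is $R\pm(\deg\varphi)F$.

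In Type I, the fixed set of $\iota$ consists of two tori, one of which is $R$. There is also a sphere
\[
D=\{\,x>-u,\ \ y\in i\rr,\ \ \zeta\in i\rr\,\}\subset X,
\]
a level set around the minimum of $Q(x)+|y|^2+2\cosh|\zeta|$.

In Type II, the fixed set $G$ has one circle in each fiber over $|\zeta|<\pi/2$, two circles over $\pi/2<|\zeta|\leq\pi$, and a figure eight over $\pm\pi/2$. So $G$ is connected with Euler characteristic $-2$, and the oval over $\zeta=\pi$ does not separate it.

On $D$ and $G$ the form $\Omega$ is real and nowhere zero, and we orient them by it. Both are totally real, so $D^2=-2$ and $G^2=2$.

\begin{lemma}\label{lem:class}
In Type I, $D$ meets $R$ in one positive transverse point. In Type II, $R\cdot G=1$. Put $R^*=D+R$ and $R^*=G-R$ respectively. Then $F,F^*$ and $R,R^*$ are mutually orthogonal hyperbolic pairs, and
\[
\lambda[\re\Omega]=R^*+pR
\]
for some $\lambda>0$. In Type II $p=1$, and in Type I every $p>1$ occurs.
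\end{lemma}

\begin{proof}
In Type I, $D\cap R$ is the point $(x,y,\zeta)=(e_2,0,0)$. There $(y,\zeta)$ are coordinates, $\Omega$ is a real multiple of $dy\wedge d\zeta$, $R=\rr^2$ and $D=i\rr^2$. With our orientations this intersection is positive.

In Type II, $\Gamma$ crosses the real circle transversally at $\zeta=0$ and $\zeta=\pi$. Over $\pi$ the real locus of the fiber is parallel to $\alpha$ and contributes nothing to $R\cdot G$. Over $0$, the conjugate $\bar\alpha$ is the continuation of the oval through the upper half plane, so $\bar\alpha=\alpha\pm\beta$ by the Picard-Lefschetz formula. Thus $\alpha,\bar\alpha$ is a basis. The real locus is a primitive invariant cycle, hence $\pm(\alpha+\bar\alpha)$, and so $R\cdot G=\pm1$.

The section and the components of the $II^*$ fibers span a lattice $L\cong U\oplus2E_8$. The involution $\iota$ negates $U$ and exchanges the copies of $E_8$. By the Lefschetz formula, its trace on the rank four lattice $L^\perp$ is the Euler characteristic of its fixed set. So the invariant part of $L^\perp$ has rank two in Type I and rank one in Type II. The classes $R,D$ in Type I, and $G$ in Type II, are invariant and miss the $II^*$ fibers, so they span it. In both types $R\in L^\perp$.

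The class $[\re\Omega]$ is invariant and orthogonal to $L$. In Type II it is therefore a positive multiple of $G$, and $R\cdot G=1$ because $\int_R\re\Omega>0$. In Type I we get
\[
p-1=\frac{\int_D\Omega}{\int_R\Omega}
=\frac{\int_{-s_0}^{s_0}h\big(\frac12-\frac{\cosh s}{c_+}\big)\,ds}{\int_0^{2\pi}h\big(\frac12+\frac{\cos s}{c_+}\big)\,ds},
\qquad 2\cosh s_0=c_+ .
\]
Since $h\geq1$ on $[0,1)$, this tends to $0$ as $c_+\to2$ and to $\infty$ as $c_+\to\infty$.
\end{proof}

\subsection{The forms}
The class $S+2F$ is nef and big. Its triple defines a morphism that embeds each smooth fiber. Pulling back the Fubini-Study form and scaling gives a closed semi-positive $(1,1)$-form $\kappa_0$ in the class $S+2F$. Put $\kappa_1=\frac12(\kappa_0-\iota^*\kappa_0)$, and let $\eta$ be an area form of total area one on $\mathbb{CP}^1$. For $0\leq f\leq f'$ define
\[
\kappa=f\kappa_1+(f'-f)\,t^*\eta,\qquad\omega_{f,f',p}=\kappa+\lambda\re\Omega .
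\]
Then
\begin{equation}\label{eq:class}
[\omega_{f,f',p}]=fF^*+f'F+R^*+pR .
\end{equation}

\begin{lemma}\label{lem:forms}
The form $\omega_{f,f',p}$ is tame. The fixed set of $\iota$ is symplectic, and if $f=0$ then so are $D$ and all $R_\varphi$. The section is symplectic if $f'>f$ and Lagrangian otherwise. The smooth fibers are symplectic if $f>0$ and Lagrangian otherwise.
\end{lemma}

\begin{proof}
Let $I$ be the complex structure. By Yau's theorem there is a hyperk\"ahler metric with complex structures $I,J,K$ such that $\lambda\re\Omega$ is the K\"ahler form of $J$. For a tangent vector $\xi\neq0$, write $\kappa(\xi,I\xi)=a^2$ with $a\geq0$. The Cauchy-Schwarz inequality gives $|\kappa(\xi,J\xi)|\leq C'a|\xi|$ for a constant $C'$. Hence
\[
\omega_{f,f',p}(\xi,(I+\epsilon J)\xi)\geq a^2-C'\epsilon a|\xi|+\epsilon|\xi|^2>0
\]
for small $\epsilon>0$. So the form tames the integrable structure $(I+\epsilon J)/\sqrt{1+\epsilon^2}$.

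For the other claims, $\kappa_1$ vanishes on the fixed set and on $S$, and is positive on smooth fibers. The form $t^*\eta$ vanishes on every surface that projects to a curve, and $\Omega$ vanishes on complex curves.
\end{proof}

\section{Hinged Pairs in $E(2)$}\label{sec:pairs}

Call a hinged pair \emph{good} if its classes $A_1,A_2$ are linearly independent with $A_i^2\geq0$, and some sphere misses $\Sigma_2$ and meets $\Sigma_1$ in one transverse point.

\begin{lemma}\label{lem:pairs}
Let $n\geq0$ be an integer, $0\leq f\leq f'$ and $p\geq1$. Some tame form in the class \eqref{eq:class} has a good pair with classes $(A_1,A_2)$ equal to
\begin{itemize}
\item[(1)] $(F^*+nF,\ R)$, if $f'>0$ and either $p>1$ or $f=0$;
\item[(2)] $(F^*+nF,\ R^*+R)$, if $f'>0$ and $p=1$;
\item[(3)] $(T+F,\ T)$, if $f=0$, where $T=R$, or $T=R^*$ and $p>1$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\omega=\omega_{f,f',p}$, and let $F_0$ be the fiber over $\zeta=\pi$. In (1) take $\Sigma_2=R$. It meets $S\cup F_0$ cleanly along the oval of $F_0$ and nowhere else.

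In (2), $G$ meets $S\cup F_0$ in that oval and in two further circles, which cross once and are disjoint from the oval. Choose a vector field $\xi$ on $G$ supported near these two circles and transverse to both. Along them $i\xi$ is transverse to $TG+TS$ and $TG+TF_0$ respectively. So a small push of $G$ along $i\xi$ gives a symplectic surface $\Sigma_2$ meeting $S\cup F_0$ only in the oval.

In both cases take $S$, $F_0$ and $n$ further regular fibers that miss $\Sigma_2$, and smooth their intersections away from $\Sigma_2$ by Lemma~\ref{lem:smooth}. We get a connected surface $\Sigma_1$ of positive area on which $\omega\geq0$. Choose an area form $\mu$ on $\Sigma_1$ with the same area, and extend a primitive of $\mu-\omega|_{\Sigma_1}$ to a $1$-form $\vartheta$ on $X$. For small $\epsilon>0$ the form $\omega+\epsilon\,d\vartheta$ is tame, and $(\Sigma_1,\Sigma_2)$ is hinged for it. The required sphere is the component of a $II^*$ fiber that meets $S$.

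In (3), let $\Sigma_2$ be $R$, or the smoothing of $R\cup D$. This is a symplectic torus of square zero, equal to $R_{1/2}$ over an arc of $\Gamma$ around $\pi$. Take a disjoint small push-off equal to $R_{1/2+\epsilon}$ over this arc. On the arc, replace the constant $\frac12+\epsilon$ by a function $\varphi$ that runs once around $\rr/\zz$, with $\varphi'\neq0$ on the way, in the direction that adds $F$ to the class. The resulting torus $\Sigma_1$ is symplectic. It meets $\Sigma_2$ cleanly in the circle where $\varphi=\frac12$, and it meets $S$ once, where $\varphi=0$. The sphere $S$ misses $\Sigma_2$.
\end{proof}

To pass to general forms we need an elementary density statement.

\begin{lemma}\label{lem:dense}
Let $A=F^*+nF+R$, and let $\omega_0$ be a real combination of $F,F^*,R,R^*$ with $\omega_0\cdot R>0$. Suppose that $\omega\in\Lambda\otimes\rr$ satisfies $\omega^2=\omega_0^2$ and $\omega\cdot A=\omega_0\cdot A$, and that $\omega(A^\perp)$ is not cyclic. Then $\omega_0$ is a limit of images of $\omega$ under isometries of $\Lambda$ fixing $A$.
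\end{lemma}

\begin{proof}
Write $\langle F,F^*,R,R^*\rangle^\perp=U_3\oplus2E_8$, where $U_3\cong U$. Let $e,e^*$ be any hyperbolic pair in $A^\perp$, and put $M=\langle A,e,e^*\rangle^\perp$. Since $\langle e,e^*\rangle^\perp\cong2U\oplus2E_8$, (L) has two consequences. Some isometry fixing $A$ carries $e,e^*$ to a basis of $U_3$, and $M$ contains a hyperbolic pair $e_1,e_1^*$. The lattice $M$ is spanned by members of its hyperbolic pairs, namely by $e_1$ and the vectors $e_1^*+x-\frac12x^2e_1$ with $x\in M$ orthogonal to $e_1,e_1^*$.

We first make $|\omega(e)|$ small and non-zero. By the above we may start with $c=\omega(e)\neq0$. If $\omega(M)\not\subset c\zz$, choose $e_1$ with $\omega(e_1)\notin c\zz$. Some hyperbolic pair $e_1+me,\,e_1^*$ then has $0<|\omega(e_1+me)|\leq|c|/2$. If $\omega(M)\subset c\zz$, then $\omega(e^*)\notin c\zz$. Choose $m$ with $\omega(e_1+me)=c$. The pair $e_1+me,\,e_1^*$ is orthogonal to $e^*-me_1^*$, so the first case applies to it. Thus we can always halve $|\omega(e)|$.

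So, after an isometry, $\omega=\epsilon e^*+\mu e+y$, where $U_3=\langle e,e^*\rangle$, $y\perp U_3$, and $\epsilon\neq0$ is as small as we wish. The lattice $M$ is now fixed, and $y-\omega_0\in M\otimes\rr$. For $x\in M$, the Eichler transvection
\[
\xi\mapsto\xi+(\xi\cdot e)x-\big(\xi\cdot x+\tfrac12x^2\,\xi\cdot e\big)e
\]
fixes $A$, keeps $\epsilon$, and replaces $y$ by $y+\epsilon x$. The coefficient $\mu$ is always determined by $2\epsilon\mu=\omega_0^2-y^2$.

Let $y_0$ be a point of $y+\epsilon M$ nearest to $\omega_0+N|\epsilon|R$ in some fixed norm. For a large constant $N$ and all small $\epsilon$ we have $0<y_0^2-\omega_0^2=O(|\epsilon|)$. Take $\theta\in E_8$ with $\theta^2=-2$, and put $y_j=y_0+j\epsilon\theta$. Then
\[
y_j^2=y_0^2+2j\epsilon\,(y_0\cdot\theta)-2j^2\epsilon^2,\qquad y_0\cdot\theta=O(|\epsilon|).
\]
The least $j>0$ with $y_j^2\leq\omega_0^2$ is $O(|\epsilon|^{-1/2})$, and for it $\omega_0^2-y_j^2=O(|\epsilon|^{3/2})$. With $y=y_j$, both $\mu$ and $y-\omega_0$ are $O(|\epsilon|^{1/2})$.
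\end{proof}

\begin{theorem}\label{thm:exist}
Under the hypotheses of Theorem~\ref{thm:main}, $(E(2),\omega)$ contains a good pair with $A_1+A_2=A$.
\end{theorem}

\begin{proof}
Write $A^2=2n$. We may rescale $\omega$, and by (S) we may apply any isometry to the pair $([\omega],A)$.

(a) By (L) we may assume $A=F^*+nF+R$. Put $\omega_0=r(F^*+f'F+R^*+pR)$, where
\[
f'=\omega(A)/r-n-1,\qquad p=[\omega]^2/2r^2-f' .
\]
For small $r>0$ we have $f'>1$ and $p>1$. Lemma~\ref{lem:pairs}(1) gives a good pair for a tame form in the class $\omega_0$, hence for tame forms in all nearby classes. Now apply Lemma~\ref{lem:dense}.

(b) We may assume $[\omega]=A=F^*+(n-1)F+R^*+R$. Since $n\geq2$, Lemma~\ref{lem:pairs}(2) applies with $f=1$ and $f'=n-1$.

In (c) and (d) we may assume, by (a), that $P=\zz$. As $\Lambda$ is unimodular, some $W\in\Lambda$ agrees with $\omega$ on $A^\perp$, and then $[\omega]=W+\mu A$ with $\mu\in\rr$. The vectors $A,W$ span a primitive sublattice of rank two, because $W$ takes the value $1$ on $A^\perp$. So by (L) the pair $A,W$ is determined up to isometry by its Gram matrix. In both cases $q=\omega(A)$ is an integer, and $q\geq2$.

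(c) Subtract a multiple of $A$ from $W$ so that $\mu\geq0$. Put $W^2=2l$ and $V=l+\mu q=[\omega]^2/2$. Let $(T,T^*)$ be $(R,R^*)$ if $V\geq1$ and $(R^*,R)$ if $V<1$. We may assume
\[
A=qT+F,\qquad W=T^*+lT,\qquad[\omega]=\mu F+T^*+VT .
\]
Up to scale this is \eqref{eq:class} with $f=0$ and $p=\max(V,1/V)$. Lemmas~\ref{lem:pairs}(3) and \ref{lem:mult} give a good pair with classes $T+F$ and $(q-1)T$.

(d) Here we can take $W=[\omega]$, and $p=W^2/2$ is a positive integer. We may assume
\[
A=F^*+nF+R,\qquad[\omega]=(q-1)F+R^*+pR ,
\]
and Lemma~\ref{lem:pairs}(1) applies with $f=0$.
\end{proof}

\section{Non-Isotopy: Seiberg-Witten Invariants of Doubles}\label{sec:sw}

\subsection{Gluing formulas}
Let $M$ be a closed oriented $4$-manifold with $b_2^+>1$. Choosing a base spin$^c$ structure, we write its Seiberg-Witten invariant as $SW_M=\sum a_xe^x\in\zz[H_2(M)]$, and put $\|SW_M\|=\sum|a_x|$. The symbol $\doteq$ means equality up to a factor $\pm e^x$. We use three gluing theorems. The first two are needed for spin$^c$ structures, and not only for their Chern classes.

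\smallskip
(G1) (\cite[\S2]{T2}; see also \cite[\S3]{Ni}.) Let $N$ be compact and connected, with boundary a union of $3$-tori, and let $\varpi\in H^2(N;\rr)$ be non-zero on each of them. There is a relative invariant $SW_N$, a formal sum over $H_2(N)$. It is locally constant in $\varpi$, and has finitely many terms below any given value of $\varpi$. Cut $M$ along disjoint $3$-tori, separating or not, on each of which a class $\varpi\in H^2(M;\rr)$ is non-zero. Then $SW_M$ is, up to $\doteq$, the product of the images of the invariants of the pieces. The invariant of $T^2\times D^2$ is $(1-e^{[T^2]})^{-1}$, and that of the complement of a fiber in $E(1)$ is $1$.

Suppose that the restriction of $H^2(N;\rr)$ to each boundary torus has rank at least two. Then the admissible $\varpi$ form a connected set, symmetric about the origin. So $SW_N$ is finite and independent of $\varpi$.

\smallskip
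(G2) (\cite{MMS}; see also \cite[Theorem 3]{Ba}.) Let $\partial N=T^3$ and $b_2^+(N)>1$. Fix a spin$^c$ structure on $N$ that is trivial on the boundary. Fill $N$ with $T^2\times D^2$, and add up the invariants of all extensions of this structure. For suitable homology orientations, the sum is a linear function of $[\partial D^2]\in H_1(\partial N)$.

\smallskip
(G3) (\cite[Theorem 3.1]{MST}, summed over characteristic classes.) Let $\Sigma\subset M$ be a connected surface of genus $g\geq2$ and square zero, whose class has infinite order. Suppose that exactly one basic class has value $2g-2$ on $\Sigma$, and that its invariant is $a$. In a fiber sum of two copies of $M$ along $\Sigma$, the invariants of the spin$^c$ structures with $c_1\cdot\Sigma=2g-2$ add up to $\pm a^2$.

\subsection{An invariant of surfaces}
Let $X$ be a closed simply connected symplectic $4$-manifold with $b_2^+>1$. Let $\Sigma\subset X$ be a connected oriented surface with $[\Sigma]\neq0$ and $\Sigma^2=n\geq0$. Blow up $n$ points of $\Sigma$ to get $\tilde\Sigma\subset\tilde X$, with exterior $W$. A framing identifies $\partial W$ with $\tilde\Sigma\times S^1$. Gluing two copies of $W$ by conjugation on $S^1$ gives a \emph{double} $\DD$. Define
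\[
\nu(\Sigma)=\sup\|SW_\DD\| ,
\]
the supremum being over all framings.

\begin{lemma}\label{lem:finite}
The number $\nu(\Sigma)$ is invariant under orientation-preserving diffeomorphisms of $X$. It is finite if $n>0$, or if $\Sigma$ is a torus.
\end{lemma}

\begin{proof}
A diffeomorphism of pairs can be isotoped to match the blow-up charts up to complex conjugation. It then lifts to the blow-ups and carries doubles to doubles.

Let $\Sigma$ be a torus with $n=0$. Then $H^1(W;\rr)=0$, so $H^2(W;\rr)\to H^2(\partial W;\rr)$ is onto. By (G1), $\|SW_\DD\|\leq\|SW_W\|^2<\infty$ for every framing.

If $n>0$, we claim that all doubles are diffeomorphic. Up to homotopy, a framing of $\tilde\Sigma$ is a normal field $\xi$ on $\Sigma$ with simple positive zeros exactly at the blown-up points. Let $\delta\subset\Sigma$ be a simple loop through exactly one of these points. Push that point once around $\delta$ by an isotopy $\psi_s$ of $(X,\Sigma)$ that is a translation near $\delta$. Then $\psi_1$ is the identity near the blown-up points, so it lifts to $\tilde X$. Along a loop $\delta'$, the winding number of $\psi_{s*}\xi$ relative to $\xi$ jumps by $\pm1$ whenever the moving zero crosses $\delta'$. Hence $\psi_1$ changes the framing by the Poincar\'e dual of $\pm\delta$. These classes generate $H^1(\Sigma;\zz)$, which proves the claim.
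\end{proof}

\subsection{Growth under braiding}

\begin{theorem}\label{thm:growth}
Let $(\Sigma_1,\Sigma_2)$ be a hinged pair in $X$ whose classes $A_1,A_2$ are linearly independent, with $A_i^2\geq0$. Put $n=A_1^2+A_2^2$ and $g=g_1+g_2-1$. Suppose that either
\begin{itemize}
\item[(i)] $g=1$ and $n=0$; or
\item[(ii)] $g\geq2$, $n>0$, exactly one basic class of $X$ has value $2g-2-n$ on $A_1-A_2$, and its invariant is odd.
\end{itemize}
Then $\nu(\Sigma(k))\geq k^2-O(k)$ as $k\to\infty$. In particular, infinitely many of the $\Sigma(k)$ are pairwise inequivalent under orientation-preserving diffeomorphisms.
\end{theorem}

\begin{proof}
Blow up $A_i^2$ points of $\Sigma_i$ outside $S^1\times B$, and let $\tilde A_i$ be the class of the proper transform. Since $\tilde A_i^2=0$, the part of each surface outside $S^1\times B$ has a framing that is $S^1$-invariant on its boundary. Inside $S^1\times B$ we use only $S^1$-invariant framings. Let $\DD_0$ be such a double of $\Sigma(0)$. All closed manifolds built from it below have the same Euler characteristic and signature as $\DD_0$, and hence have $b_2^+\geq7$.

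\smallskip
\emph{Step 1: surgery.} Let $c\subset B$ be a circle in a level disk that encloses both strands. Let $c'$ be its copy in the other half of $\DD_0$. Delete neighborhoods of $S^1\times c$ and $S^1\times c'$ from $\DD_0$ to get a manifold $V$. Write $m,\ell$ for the meridian and the longitude of either circle. With $\ell$ suitably oriented, filling along $m+k\ell$ adds $k$ full twists to the braid. Doing this on both sides gives a double $\DD_k$ of $\Sigma(k)$. Filling both along $\ell$ gives a closed manifold $Z$, with core tori $v$ and $v'$.

The spin$^c$ structures on $Z$ with a given restriction to $V$ form a coset of $\langle v,v'\rangle$. Suppose that the coefficients of $SW_Z$ over some coset have sum $a\neq0$. By the adjunction inequality, the corresponding structure on $V$ is trivial on $\partial V$. Applying (G2) to each torus in turn, the invariants of its extensions to $\DD_k$ add up to $\pm ak^2+O(k)$. So it suffices to find such a coset.

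\smallskip
\emph{Step 2: cutting $Z$.} Let $B_0$ be the result of $0$-surgery on $c\subset B$. The level disk bounded by $c$ and a meridian disk of the new solid torus form a sphere $\Xi\subset B_0$ that meets the braid twice. Deleting a neighborhood of the braid from $\Xi$ leaves an annulus. This annulus and its copy in the other half form a torus $\Theta$. Put $Y=S^1\times\Theta\subset Z$.

Each of $v,v'$ meets $\{\mathrm{pt}\}\times\Theta$ once. So $Y$ does not separate, and the class dual to $v$ is non-zero on $Y$. Let $N$ be $Z$ cut along $Y$, with gluing map $j:N\to Z$.

Cutting $B_0$ along $\Xi$ gives $B$ minus two balls, one above and one below the level of $c$. The upper parts of the strands end on the upper ball, and the lower parts on the lower ball. Choose a ball bounded by $\Xi$ that contains an unknotted framed arc joining the two marked points, and glue a copy of it to each side of the cut. We recover $B$, now containing one arc that joins the two top endpoints and one that joins the two bottom endpoints.

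The corresponding surface $\tilde\Sigma_\infty\subset\tilde X$ is connected and orientable, of genus $g$ and class $\tilde A_1-\tilde A_2\neq0$. Let $W$ be its exterior and $\DD_\infty$ its double. The exterior of an unknotted arc in a ball, doubled along the tube around the arc, is a solid torus whose core is a meridian of the arc. Hence $\DD_\infty$ is obtained from $N$ by attaching $T^2\times D^2$ to both copies of $Y$ \emph{by the same map}. The cores $\rho_+,\rho_-$ are the rim tori of two circles on $\tilde\Sigma_\infty$. Each circle is non-separating, and together they separate.

It follows that $\rho_-=\pm\rho_+$ in $H_2(\DD_\infty)$. The class $\rho=\rho_+$ has infinite order. Indeed, some loop in $\partial W$ meets $\rho$ once, and a multiple of that loop bounds on both sides because $H_1(W;\mathbb Q)=0$.

A real class on $\DD_\infty$ that is non-zero on $\rho$ is non-zero on both copies of $Y$, but vanishes on $\Theta$. Together with the dual of $v$, it shows that $H^2(N;\rr)$ restricts with rank at least two to both boundary tori. If $i:N\to\DD_\infty$ is the inclusion, (G1) therefore gives
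\begin{equation}\label{eq:glue}
j_*SW_N\doteq SW_Z,\qquad i_*SW_N\doteq(1-e^{\rho_+})(1-e^{\rho_-})\,SW_{\DD_\infty}.
\end{equation}

\smallskip
\emph{Step 3: homology.} The cores of the two surgery solid tori are cut by $\Theta$ into arcs. Join their ends by the same path on each copy of $\Theta$, chosen to pass once from one annulus to the other. The product of the resulting loop with $S^1$ is a class $\tau\in H_2(N)$. With suitable orientations, $j_*\tau=v-v'$.

Put $K=j_*^{-1}\langle v,v'\rangle$. Classes coming from $N$ have zero intersection with $\Theta$, so $K=\zz\tau+\ker j_*$. By Mayer-Vietoris, $\ker j_*$ consists of the differences between the two copies of a class in $H_2(Y)$. Since the two fillings agree, $i_*$ sends such a difference to a multiple of $\rho_+-\rho_-$, which is $0$ or $2\rho$. Writing $\tau$ also for $i_*\tau$, we obtain
\begin{equation}\label{eq:K}
i_*K\subset\langle2\rho,\tau\rangle .
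\end{equation}

Next we show that $\rho\notin\langle2\rho,\tau\rangle$. By linear independence there is $x\in H_2(\tilde X)$ with $x\cdot\tilde A_1=x\cdot\tilde A_2\neq0$. It is represented in the interior of the first copy of $W$, so $x\cdot\rho=0$. The part of $\tau$ in that copy is an annulus whose two boundary circles cut $\tilde\Sigma_\infty$ in two. Together with one of the two pieces, it forms a cycle that agrees with $\tilde\Sigma_1$ outside $S^1\times B$. Hence $x\cdot\tau=\pm x\cdot\tilde A_1\neq0$, and $\rho,\tau$ are linearly independent.

\smallskip
\emph{Step 4: parity.} We claim that the coefficients of $SW_{\DD_\infty}$ have odd sum over some coset of $\langle\rho,\tau\rangle$.

In case (ii), the blow-up formula and the adjunction inequality show that exactly one basic class of $\tilde X$ has value $2g-2$ on $\tilde\Sigma_\infty$, and its invariant is odd. By (G3), the invariants of $\DD_\infty$ with $c_1\cdot\tilde\Sigma_\infty=2g-2$ have odd sum. Two $S^1$-invariant surfaces in general position are disjoint, so $\rho$ and $\tau$ are orthogonal to $\tilde\Sigma_\infty$. This set of spin$^c$ structures is therefore a union of cosets, and the claim follows.

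In case (i), let $\phi:\DD_\infty\to X$ be the folding map, which collapses $\partial W$ onto the surface. It sends $\rho$ and $\tau$ into $S^1\times B$, so it kills their classes. By (G1),
\[
\phi_*SW_{\DD_\infty}\doteq(1-e^{A_1-A_2})^2\,SW_X^2 .
\]
This is non-zero modulo $2$, since the canonical class of $X$ has invariant $\pm1$ and $\mathbb F_2[H_2(X)]$ is a domain. The claim follows again.

\smallskip
\emph{Step 5: conclusion.} Suppose that $SW_Z$ sums to zero over every coset of $\langle v,v'\rangle$. By \eqref{eq:glue}, $SW_N$ sums to zero over every coset of $K$. By \eqref{eq:K}, $i_*SW_N$ then vanishes in the group ring of $H_2(\DD_\infty)/\langle2\rho,\tau\rangle$. In that ring
\[
(1-e^{\rho_+})(1-e^{\rho_-})=2(1-e^\rho),
\]
so the image of $SW_{\DD_\infty}$ is invariant under translation by $\rho$. This element has order exactly two. Hence $SW_{\DD_\infty}$ has even sum over every coset of $\langle\rho,\tau\rangle$, contradicting Step 4.

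So the coset required in Step 1 exists. The last assertion of the theorem follows from Lemma~\ref{lem:finite}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the good pair of Theorem~\ref{thm:exist}. Applying Lemma~\ref{lem:mult} to each member gives a hinged pair with classes $dA_1$ and $dA_2$. By Lemma~\ref{lem:braid}, the surfaces $\Sigma(k)$ are connected and symplectic and represent $dA$. The only basic class of $E(2)$ is $0$, its invariant is $\pm1$, and $2g-2=(dA)^2$. So Theorem~\ref{thm:growth} applies. Every diffeomorphism of $E(2)$ preserves orientation.

If $d=1$, the sphere in the definition of a good pair meets each $\Sigma(k)$ once, so the complements are simply connected. Homologous surfaces of the same genus with simply connected complements are topologically isotopic (\cite[Theorem F]{Bo}, \cite{Su}).
\end{proof}

\subsection{The remaining tori}
Condition (c) is the exact limit of what these invariants can detect.

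\begin{proposition}\label{prop:blind}
In the setting of Theorem~\ref{thm:main}, suppose instead that $A^2=0$ and $P=\omega(A)\zz$. For every symplectic torus $T$ in the class $A$, the only basic classes of $E(2)\#_{T=F}E(1)$ are plus and minus its canonical class, and $\nu(T)\leq4$.
\end{proposition}

\begin{proof}
Let $W$ be the exterior of $T$. The fiber sum has a symplectic form $\omega'$ whose class restricts to $[\omega]$ on $W$ \cite{Go}. The canonical classes of $E(2)$ and $E(1)$ have areas $0$ and $-\omega(A)$, so the canonical class $K$ of the sum has $\omega'(K)=-\omega(A)+2\omega(A)=\omega(A)$.

Base the invariant of the sum at the canonical spin$^c$ structure. By \cite{T1}, each term $e^x$ has $0\leq\omega'(x)\leq\omega'(K)$, with equality only for $x=0$ and $x=K$, whose coefficients are $\pm1$. By (G1), $x$ comes from $H_2(W)$. Hence $\omega'(x)\in P=\omega(A)\zz$, and $x$ is $0$ or $K$.

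Since the complement of a fiber in $E(1)$ is simply connected, $H_2(W)$ injects into the homology of the sum. Thus $\|SW_W\|=2$, and $\nu(T)\leq4$ as in Lemma~\ref{lem:finite}.
\end{proof}

\begin{remark}
Such a torus $T$ exists: take $q=1$ in the proof of Theorem~\ref{thm:exist}(c). So the classes $dA$ with $d\geq2$ contain infinite families by \cite{FS4}.
\end{remark}

\section{Generalization to Other Elliptic Surfaces}

Theorem~\ref{thm:growth} is not special to $E(2)$. When $b_2^+>1$, the adjunction inequality bounds the self-intersection of a surface of genus $g\geq2$ by $2g-2$. Every positive value up to this bound occurs.

\begin{theorem}
Let $g\geq2$ and $1\leq s\leq2g-2$. For a suitable symplectic form, $E(2g-s)$ contains infinitely many homologous connected symplectic surfaces of genus $g$ and self-intersection $s$ that are topologically isotopic but pairwise not smoothly isotopic.
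\end{theorem}

\begin{proof}
Put $n=2g-s\geq2$ and write $E(n)=E(1)\#_FE(n-1)$. Let $S$ be a section and $R$ a rim torus disjoint from it. As in \cite[\S5]{EP2}, a small perturbation of the form of the fibration makes $R$ symplectic, while $S$ and the fibers stay symplectic \cite[Lemma 1.6]{Go}.

Let $\Sigma_1$ be the smoothing of $S$ and $g$ fibers, exactly one of which meets $R$. Then $(\Sigma_1,R)$ is a hinged pair with linearly independent classes, and $\Sigma_1^2=2g-n=s$. The basic classes of $E(n)$ are multiples of $F$. The only one with value $2g-2-s=n-2$ on $\Sigma_1-R$ is $(n-2)F$, whose invariant is $\pm1$. So Theorem~\ref{thm:growth} applies. A nodal fiber is an immersed sphere meeting each $\Sigma(k)$ once. The complements are therefore simply connected, and the surfaces are topologically isotopic.
\end{proof}

\end{document}
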